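\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}
\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\w{\omega}\def\e{\varepsilon}\def\ev{\mathbf e}\def\one{\mathbf 1}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cR{\mathcal R}
\def\sD{\mathsf D}\def\sF{\mathsf F}\def\sff{\mathsf f}\def\sv{\mathsf v}
\def\Gb{\overline G}\def\Wb{\overline W}

\begin{document}
\title[Sharp regularity of the shape function]{Sharp regularity of the shape function for solid-on-solid last-passage percolation in every dimension}
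\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Curvature exponent, directed polymer, KPZ relation, last-passage percolation, shape function.}
\subjclass[2020]{60K35, 60K37}

\begin{abstract}
We consider directed last-passage percolation on $\Z^{1+d}$, for any $d\ge1$. Paths pay a Lipschitz cost for transversal moves and collect i.i.d.\ weights with a slowly decaying tail, for instance Pareto or lognormal. The model has no continuous symmetry and no known exact solution. We prove that its shape function is $C^{1,1-\e}$ for every $\e>0$. Thus the curvature exponent is at least $2$ in every direction, and it equals the predicted value $2$ for almost every tilt. For weights with all moments we deduce the KPZ inequality $\chi\le(2\xi-1)^+$ in every direction, with no unproved hypothesis.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns directed last-passage percolation on $\Z\times\Z^d$ with $d\ge1$ arbitrary. A path occupies a site $\gamma_t\in\Z^d$ at each time $t$, collects the i.i.d.\ weight found there, and pays for each move. The \emph{last-passage time} is
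\be\label{Gn}
G_n(x)=\max_{\gamma_0=0,\ \gamma_n=x}\Bigl\{\sum_{t=1}^{n-1}\w_{t,\gamma_t}-\sum_{t=1}^nK(\gamma_t-\gamma_{t-1})\Bigr\}.
\ee
The basic example, $K(x)=\kappa|x|$, is the solid-on-solid directed polymer at zero temperature. It can also be viewed as a model of nearest-neighbor paths that never step back in time, with random weights on the time-like edges and cost $\kappa$ on the others. To first order $G_n(\lfloor nv\rfloor)\approx ng(v)$, where the \emph{shape function} $g$ is deterministic and concave.

Much of the theory of such models waits on the regularity of $g$. Georgiou, Rassoul-Agha and Sepp\"al\"ainen \cite{GRS} constructed stationary cocycles for the planar corner growth model, and their cleanest theorems on Busemann functions and geodesics assume differentiability or strict concavity. The study of fluctuations needs more \cite{New,NP}. Suppose that $g$ separates from its tangent plane at $v$ like $|w|^\alpha$ at distance $|w|$. The fluctuation exponent $\chi$ and the wandering exponent $\xi$ should then satisfy $\chi=\alpha\xi-(\alpha-1)$ \cite{AD,ADH}. The \emph{curvature exponent} $\alpha$ is predicted to be $2$ in all dimensions, which gives the Kardar--Parisi--Zhang (KPZ) relation $\chi=2\xi-1$.

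Convexity does not settle this. Alexandrov's theorem gives $\alpha\ge2$ for almost every direction, and $\alpha\le2$ in the direction dual to almost every tilt. These two sets of directions can be disjoint, because the gradient of a concave function can be singular. Concavity alone therefore yields no direction with $\alpha=2$.

Earlier work falls into two groups. The first uses a continuous symmetry. Rotation invariance forces a round limit shape \cite{AB,BSS}, and Bakhtin and Dow \cite{BD1,BD2} proved differentiability for a broad class of continuum models by shearing the environment. A lattice admits no small shears. The second group is planar. OpenAI \cite{OAI} recently obtained differentiability and strict convexity for exponential first-passage percolation on $\Z^2$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} carried differentiability over to the corner growth model with general weights. An unrefereed draft claiming uniform curvature in the plane is discussed in \cite{Spe}. We know of no earlier work that identifies the curvature exponent of an i.i.d.\ lattice model when $d\ge2$.

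We prove that $\alpha\ge2$ in \emph{every} direction and every dimension. Hence $\alpha=2$ for almost every tilt. The result has limits. It needs a Lipschitz cost, so it does not cover the corner growth model, whose steps are constrained. It allows weights with all moments, but not exponential or lighter tails. It gives $C^{1,1-\e}$ rather than $C^{1,1}$, and it does not give $\alpha\le2$ in every direction.

Here is the idea. Translating the environment by one lattice unit from some time onward has the same effect in law as moving the endpoint. The second difference of $\E G_n$ is therefore the mean interaction of two such shifts, whatever their times. If the shifts were infinitesimal changes of the weights, convexity would make the matrix of interactions positive semidefinite. A positive semidefinite $m\times m$ matrix with bounded diagonal cannot have all its off-diagonal entries much below $-1/m$. This would be the desired bound.

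A unit shift is not infinitesimal, and it acts on all competing paths at once. We replace it by a polynomial approximation of its logarithm. After averaging over a thin slab, this operator obeys the Leibniz rule up to a negligible error. It then acts separately on each cluster of competing paths, as a bounded velocity. The velocities form a Gram matrix with respect to the measure of ties between geodesics, and this matrix approximates the interactions with summable errors.

Several ingredients have known origins. The shifts are a discrete substitute for the shears of \cite{BD1}. The link between curvature and nearly degenerate ground states is part of the droplet picture of Hwa and Fisher \cite{HF}. Lemma~\ref{lm:near} is a modification and counting argument in the tradition of \cite{BK,LN}. The passage to the limit in Section~\ref{sec:limit} follows ideas of Alexander \cite{Ale}, and Section~\ref{sec:kpz} adapts arguments of Chatterjee \cite{Cha} and Auffinger and Damron \cite{AD}.

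\smallskip
{\bf Organization of the paper.}
Section~\ref{sec:results} states the results. Section~\ref{sec:slab} constructs the velocities in a single slab. Section~\ref{sec:ties} treats ties and near ties. Section~\ref{sec:curv} proves the curvature bounds and Section~\ref{sec:kpz} the KPZ inequality. Appendix~\ref{app:smooth} proves the smoothing estimate on which Section~\ref{sec:slab} rests. Appendix~\ref{app:tail} contains tail estimates.

\smallskip
{\bf Notation and conventions.}
We write $|x|$ for the $\ell^1$ norm, $\ev$ for a coordinate vector of $\Z^d$, and $\|\gamma\|=\sum_t|\gamma_t-\gamma_{t-1}|$. A \emph{layer} is a set $\{t\}\times\Z^d$. Constants $C$ may change from line to line and never depend on $n$. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$. An event holds \emph{with overwhelming probability} if its complement has negligible probability.

\section{Main results}\label{sec:results}

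\subsection{Assumptions}
The cost $K:\Z^d\to\R$ satisfies, for some $\kappa_0,\kappa>0$,
\be\label{ass:K}
K(x)\ge\kappa_0|x|\qquad\text{and}\qquad |K(x)-K(y)|\le\kappa|x-y|.
\ee
It need not be symmetric or convex. The weights are positive and i.i.d., with distribution function $F$ and a density $f$ that is positive and $C^1$ on $(0,\infty)$. For some $p>d+1$, $q\ge0$ and $C_0>0$,
\be\label{ass:f}
\begin{gathered}
\E[\w^p]<\infty,\qquad f'\ge-C_0f\ \text{ on }(0,1],\\
|f'(y)|\le C_0\,y^{-1}\log^q(2y)\,f(y)\ \text{ for }y\ge1.
\end{gathered}
\ee
These assumptions are in force throughout. Examples are the Pareto densities $\tau(1+y)^{-\tau-1}$ for all $\tau>d+1$, and the lognormal densities. The laws that satisfy \eqref{ass:f} are weakly dense among all laws on $[0,\infty)$. Integration of \eqref{ass:f} gives
\be\label{raise}
f(y)\le\exp\bigl(C\log^{q+1}(2+x)\bigr)\,f(y+x)\qquad\text{for }y>0,\ x\ge0.
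\ee

\subsection{Last-passage percolation}
The expression in braces in \eqref{Gn} is the \emph{value} of $\gamma$. The maximum is attained and integrable (Appendix~\ref{app:tail}), and the maximizing path, or \emph{geodesic}, is almost surely unique. The mean $\Gb_n(x)=\E G_n(x)$ is superadditive in $(n,x)$ and $\kappa$-Lipschitz in $x$. As usual it follows that
\[g(v)=\lim_{n\to\infty}n^{-1}\Gb_n(\lfloor nv\rfloor),\qquad v\in\R^d,\]
exists, is concave and Lipschitz, and satisfies $\Gb_n(x)\le ng(x/n)$. By the subadditive ergodic theorem, $g(v)$ is also the almost sure limit of $n^{-1}G_n(\lfloor nv\rfloor)$.

\subsection{Curvature}
\begin{theorem}\label{th:main}
The function $g$ is differentiable on $\R^d$. For every $\e\in(0,1)$ and $R<\infty$ there is a constant $C$ such that
\be\label{taylor}
0\le g(v)+\nabla g(v)\cdot w-g(v+w)\le C|w|^{2-\e}\qquad\text{for }|v|,|w|\le R.
\ee
In particular $\nabla g$ is locally H\"older continuous with every exponent less than $1$.
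\end{theorem}

This comes from an estimate at finite size.

\begin{theorem}\label{th:finite}
For every $\e>0$ there is a constant $C$ such that, for all $n$, all $|x|\le n^3$ and all integers $1\le r\le n$,
\[2\Gb_n(x)-\Gb_n(x+r\ev)-\Gb_n(x-r\ev)\le Cn^\e\,(1+r^2/n).\]
\end{theorem}

The exponent $2$ is sharp. Let $H(h)=\sup_v\{g(v)+h\cdot v\}$ be the point-to-line limit with tilt $h$. It is finite near the origin.

\begin{corollary}\label{cor:two}
For Lebesgue almost every $h$ in the interior of $\{H<\infty\}$, the direction $v=\nabla H(h)$ satisfies
\[\lim_{w\to0}\frac{\log\bigl(g(v)+\nabla g(v)\cdot w-g(v+w)\bigr)}{\log|w|}=2.\]
The set of directions with this property has Hausdorff dimension $d$.
\end{corollary}

\subsection{Scaling exponents}
We use upper exponents, which always exist. Let $\chi(v)$ be the infimum of those $\theta>0$ for which there is $\rho>0$ such that
\[|G_n(x)-ng(x/n)|\le n^\theta\]
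with overwhelming probability, uniformly in $|x-nv|\le\rho n$. Define $\xi(v)$ in the same way, with the requirement that the geodesic satisfy $\max_t|\gamma_t-tx/n|\le n^\theta$.

\begin{theorem}\label{th:kpz}
Assume in addition that the weights have all moments. Then $\chi(v)\le\max\{2\xi(v)-1,\,0\}$ for every $v\in\R^d$.
\end{theorem}

The proofs of this inequality in \cite{AD,Cha} assume that the exponents exist in a strong sense and do not depend on the direction. The reverse inequality is the one that follows from positive curvature \cite{NP}, and we do not pursue it here.

\section{Shifts across a slab}\label{sec:slab}

From here until Section~\ref{sec:limit}, $n$ is large and $\Z^d$ is replaced by the torus $\T=(\Z/N\Z)^d$. Here $N=n^{C_1}$, and $C_1$ is the integer from Lemma~\ref{lm:torus}. The cost of a step on $\T$ is the least cost of its lifts. It still satisfies \eqref{ass:K}, and we still call it $K$.

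\subsection{Scales and the logarithm of the shift}
Put
\[b=\bigl\lceil e^{(\log\log n)^2}\bigr\rceil,\qquad k=\Bigl\lceil\frac{\log n}{\log\log n}\Bigr\rceil,\qquad \ell=\Bigl\lceil\frac b{1-F(b^2)}\Bigr\rceil,\qquad L=k\ell.\]
By \eqref{raise}, $\log L\le(\log\log n)^C$. Thus $L$ and $C^k$ are $n^{o(1)}$. Also $k=b^{o(1)}$, and both $e^{-b}$ and $(Ck/b)^{k/2}$ are negligible.

For a function $\varphi$ on $\{0,\dots,k\}$ let $\Delta\varphi(j)=\varphi(j+1)-\varphi(j)$, and define
\[\sD\varphi=\sum_{r=1}^k\frac{(-1)^{r-1}}r\,\Delta^r\varphi(0)=\sum_{j=0}^ka_j\varphi(j).\]
This is the derivative at $0$ of the polynomial of degree at most $k$ that interpolates $\varphi$. We have $\sum a_j=0$ and $\sum|a_j|\le2^{k+1}$.

For a function $\Pi$ on $\{0,\dots,k\}^2$ there is an approximate Leibniz rule:
\be\label{leib}
\bigl|\sD[\Pi(j,j)]-\sD[\Pi(j,0)]-\sD[\Pi(0,j)]\bigr|\le C^k\max_{\substack{r,r'\le k\\ r+r'>k}}\bigl|\Delta_1^r\Delta_2^{r'}\Pi(0,0)\bigr|.
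\ee
To see this, expand $\Pi(j,j')=\sum_{r,r'\le k}\binom jr\binom{j'}{r'}\Delta_1^r\Delta_2^{r'}\Pi(0,0)$. On the terms with $r+r'\le k$, the operator $\sD$ is a true derivative and the rule is exact.

\subsection{Peaks and records}\label{sec:peaks}
A \emph{slab} consists of $L$ consecutive layers, labeled $1,\dots,L$ in this section. It is divided into $k$ \emph{sections} of $\ell$ layers each. We shall reveal a blurred picture of the large weights in the slab. The randomness that remains is bounded, and yet it is enough to smooth out a shift.

Let $\lambda=f/F$, so that $F(y)=\exp(-\int_y^\infty\lambda)$. By \eqref{ass:f}, $\lambda\ge e^{-C_0}$ on $(0,1]$, while $\lambda(y)$ and $|(\log\lambda)'(y)|$ are at most $Cy^{-1}\log^q(2y)$ for $y\ge1$. Define $\nu$ on $\R$ by
\[\nu(y)=\lambda(y)\quad\text{for }y\ge b^2,\qquad \nu(y)=\lambda(b^2)\,e^{-(b^2-y)/b}\quad\text{for }y<b^2.\]
For large $n$ these bounds show that $\nu\le\lambda$ on $(0,\infty)$, that $\int\nu\le1$, and that $\log\nu$ is $b^{-1}$-Lipschitz.

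At each site of the slab place an independent Poisson process with intensity $\nu(y)\,dy$. We call its points \emph{peaks}. A peak has a layer $t$, a position $x$ and a value $y$. Give each site also an independent \emph{background} value in $(0,b^2]$, with distribution function $F(y)\exp(\int_y^\infty\nu)$. The largest value at a site has distribution $F$, and we take it to be the weight of the site. Peaks and backgrounds are both called \emph{items}.

Attach to each peak independent variables $\zeta^0,\zeta^1,\dots,\zeta^k$. The variable $\zeta^0$ has density proportional to $e^{-2|s|/b}$ on $|s|\le b^2$. The others are integers, with mass function proportional to $e^{-|s|/(Lb)}$ on $|s|\le Lb^2$. The \emph{record} of the peak is
\[\bigl(t,\ x+(\zeta^1+\dots+\zeta^k)\ev,\ y+\zeta^0\bigr).\]
Let $\cR$ be the $\sigma$-algebra generated by the set of records. We identify peaks by their records.

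By the marking theorem, given $\cR$, the backgrounds, the values of the peaks, and the variables $\zeta^1,\dots,\zeta^k$ of all peaks are independent. The backgrounds and the $\zeta^i$ keep their laws. A peak with recorded value $y'$ has a value with density proportional to
\be\label{post}
\nu(y)\,e^{-2|y-y'|/b}\qquad\text{on }|y-y'|\le b^2.
\ee
The logarithm of this expression is $3b^{-1}$-Lipschitz. If we drop the restrictions on the ranges of $y$ and $\zeta^1,\dots,\zeta^k$, the conditional law of one peak changes by at most $Cke^{-b}$ in total variation.

In the rest of this section $\eta$ denotes a nonnegative $\cR$-measurable random variable with negligible mean. It may change from line to line, but it depends on nothing except $\cR$.

\subsection{Routes}
A \emph{route} $\sigma$ consists of an \emph{entry} $\sigma_0\in\T$, one item in each layer of the slab, and an \emph{exit} $\sigma_{L+1}\in\T$. Let $\sigma_t$ be the position of its item in layer $t$. \emph{Boundary data} are two functions $\phi^-,\phi^+:\T\to[-\infty,\infty)$, neither identically $-\infty$. For $0\le j\le k$ put
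\[K_j(x)=K(x+j\ev)-\kappa j,\]
and define the value of $\sigma$ under the $j$th shift by
\begin{align*}
W_j(\sigma)=\phi^-(\sigma_0)+\phi^+(\sigma_{L+1})&+(\text{sum of the values of its items})\\
&-K_j(\sigma_1-\sigma_0)-\sum_{t=2}^{L+1}K(\sigma_t-\sigma_{t-1}).
\end{align*}
By \eqref{ass:K},
\be\label{mono}
W_0\le W_j\le W_0+2\kappa k.
\ee
Let $\Wb(\sigma)$ be $W_0(\sigma)$ computed with all backgrounds set to zero and all peaks replaced by their records. This is $\cR$-measurable. For a deterministic $B=CkL^2b^2\ge3$ we have, surely,
\be\label{tame}
\Wb(\sigma)-B\le W_j(\sigma)\le\Wb(\sigma)+B\qquad\text{for all $\sigma$ and $j$.}
\ee

For $S\subset\T$ let $G_{S,j}$ be the maximum of $W_j$ over routes with exit in $S$, and let $Y_{S,j}$ be the exit of a best route. Routes with different items almost surely have different values. Any remaining ties, between entries or between exits, are broken by a fixed order on $\T$. We omit $S$ when $S=\T$, and we omit $j$ when $j=0$. Put
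\[\sF_{S,j}(u)=\P(G_{S,j}\le u\mid\cR),\qquad \sff_S(u)=\varliminf_{\delta\downarrow0}\frac{\sF_S(u)-\sF_S(u-\delta)}\delta.\]
The function $\sF_S$ is absolutely continuous and $\sff_S$ is a version of its density. The operators $\Delta$ and $\sD$ always act on the index $j$, at $j=0$.

Call a route \emph{regular} if it uses a peak in each section. Let $\Omega_0$ be the event that, for every $j\le k$ and every choice of entry and exit, the best route is regular. Then
\be\label{reg}
\P(\Omega_0^c)\le k(k+1)|\T|^2e^{-b}.
\ee
Indeed, fix $j$, the entry, the exit and a section. The event that a given sequence of sites is the best one is increasing in the weights of those sites. By Harris' inequality, conditionally on that event, its $\ell$ weights in the section are all at most $b^2$ with probability at most $F(b^2)^\ell\le e^{-b}$. A weight above $b^2$ is the value of a peak, and \eqref{reg} follows.

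The next lemma is proved in Appendix~\ref{app:smooth}.

\begin{lemma}\label{lm:smooth}
For all boundary data, all $S\subset\T$, all $u\in\R$ and all $k/2<r\le k$, we have $|\Delta^r\sF_S(u)|\le\eta$.
\end{lemma}

\subsection{Velocities}
For $u\in\R$ let
\[\Sigma(u)=\{\sigma:\Wb(\sigma)>u-B-1\}.\]
Routes outside $\Sigma(u)$ never have value above $u-1$. Two routes in $\Sigma(u)$ are \emph{adjacent} if they share an item or have the same exit. A \emph{$u$-cluster} is the set of exits of a connected component of this graph. The clusters are disjoint and $\cR$-measurable, and they change at only finitely many values of $u$. Routes of $\Sigma(u)$ in different components use different items. Hence, given $\cR$,
\be\label{indep}
\text{the variables $G_{\cC,j}\vee(u-1)$ are independent for distinct $u$-clusters $\cC$.}
\ee
We say that $S$ \emph{splits} a cluster if both $S$ and $S^c$ meet it.

Put $\Gamma=4\kappa k\sum_j|a_j|=n^{o(1)}$. If $y$ lies in the $u$-cluster $\cC$, define the \emph{velocity} $V(y,u)$ to be the point of $[-\Gamma,\Gamma]$ closest to
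\[-\,\sD\sF_\cC(u)\,/\,\sff_\cC(u).\]
Set $V(y,u)=0$ if $y$ lies in no cluster or if $\sff_\cC(u)\in\{0,\infty\}$. The velocity is determined by $\cR$ and the boundary data. Define the density $\sv_S$ by
\[\sv_S(u)\,du=\E\bigl[V(Y_S,G_S);\ G_S\in du\bigm|\cR\bigr].\]

\begin{lemma}\label{lm:flux}
For all boundary data, for almost every $u$, and for every $S$ that splits no $u$-cluster,
\[|\sD\sF_S(u)+\sv_S(u)|\le\eta.\]
\end{lemma}

\begin{proof}
Let $\Omega_1$ be the event that $\Omega_0$ holds and that no peak has a value within $2\kappa k$ of the top of its range in \eqref{post}. Then $\P(\Omega_1^c\mid\cR)\le\eta$.

Fix any $S$ and any $s\in[0,2\kappa k]$. On $\Omega_1$, add $s$ to the value of the first peak on the best route with exit in $S$. That route remains the best one, so this map is injective, and it increases $G_S$ by $s$. It multiplies the conditional density of the configuration by at least $e^{-6\kappa k/b}\ge1/2$. So for almost every $u$, the density of $G_S$ on $\Omega_1$, evaluated at $u-s$, is at most $2\sff_S(u)$. Integration over $s$ gives, for almost every $u$,
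\[\P(u-2\kappa k<G_S\le u\mid\cR)\le4\kappa k\,\sff_S(u)+\eta.\]
By \eqref{mono} and $\sum a_j=0$ it follows that $|\sD\sF_S(u)|\le\Gamma\sff_S(u)+\eta$. Writing $V_\cC$ for the velocity on a $u$-cluster $\cC$, we obtain
\[|\sD\sF_\cC(u)+V_\cC\,\sff_\cC(u)|\le\eta.\]

Now suppose that $S$ splits no $u$-cluster. By \eqref{indep}, for almost every $u$,
\[\sF_{S,j}(u)=\prod_{\cC\subset S}\sF_{\cC,j}(u),\qquad \sv_S(u)=\sum_{\cC\subset S}V_\cC\,\sff_\cC(u)\prod_{\cC'\subset S,\ \cC'\ne\cC}\sF_{\cC'}(u).\]
Add the clusters one at a time. At each step apply \eqref{leib} to $\Pi(j,j')=\sF_{S',j}(u)\sF_{\cC,j'}(u)$, where $S'$ is the union of the clusters added so far. If $r+r'>k$, then one of $r,r'$ exceeds $k/2$, so Lemma~\ref{lm:smooth} bounds the error by $\eta$. There are at most $|\T|$ steps.
\end{proof}

Let $\Wb^*=\max_\sigma\Wb(\sigma)$ and $u_0=\Wb^*-B-1$. The next lemma says that $\sD$ acts as if the value of each route moved with its velocity.

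\begin{lemma}\label{lm:move}
The following hold for all boundary data.
\begin{enumerate}
\item[(a)] $\bigl|\sD\,\E[G_j\mid\cR]-\E[V(Y,G)\mid\cR]\bigr|\le\eta$.
\item[(b)] If $A\subset\T$ splits no $u_0$-cluster, then
\[\Bigl|\sD\,\P(Y_j\in A\mid\cR)-\int_{u_0}^\infty(\sff_{A^c}\sv_A-\sff_A\sv_{A^c})\,du\Bigr|\le\eta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{tame}, every $G_j$ lies in $[\Wb^*-B,\Wb^*+B]$. Integrating Lemma~\ref{lm:flux} with $S=\T$ over this interval gives (a).

For (b), note that $G_j>u_0$ surely, so that $\sF_{A,j}(u_0)\sF_{A^c,j'}(u_0)=0$ for all $j,j'$. Put
\[\Pi(j,j')=\int_{u_0}^\infty\sF_{A^c,j'}\,d\sF_{A,j}=1-\int_{u_0}^\infty\sF_{A,j}\,d\sF_{A^c,j'}.\]
By \eqref{indep}, $\P(Y_j\in A\mid\cR)=\Pi(j,j)$. When $r+r'>k$, Lemma~\ref{lm:smooth} bounds $\Delta_1^r\Delta_2^{r'}\Pi$ by $\eta$. Use the first formula for $\Pi$ if $r'>k/2$ and the second if $r>k/2$. So \eqref{leib} shows that $\sD[\Pi(j,j)]$ is within $\eta$ of
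\[\int_{u_0}^\infty(\sff_A\,\sD\sF_{A^c}-\sff_{A^c}\,\sD\sF_A)\,du.\]
For $u\ge u_0$ every $u$-cluster lies inside a $u_0$-cluster. Hence Lemma~\ref{lm:flux} applies to both $A$ and $A^c$.
\end{proof}

The velocity is unchanged when one constant is added to both $\phi^-$ and $u$. It is also local, in the following exact sense.

\begin{lemma}\label{lm:local}
Let $y$ lie in the $u$-cluster $\cC$. Let $\tilde\phi^-\le\phi^-$, with equality at the entry of every route in $\Sigma(u)$ whose exit is in $\cC$. Then replacing $\phi^-$ by $\tilde\phi^-$ does not change $V(y,u)$.
\end{lemma}

\begin{proof}
The replacement can only shrink $\Sigma(u)$, and it leaves the component that defines $\cC$ intact. So $\cC$ is still a cluster, and each $\sF_{\cC,j}$ is unchanged on $[u-1,u]$.
\end{proof}

\section{Ties and near ties}\label{sec:ties}

We return to paths from $(0,0)$ to $(n,x)$ on the torus, and we write $G$ for the last-passage time. All estimates are uniform in $x\in\T$. Let
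\[\Lambda=L+1,\qquad m=\lfloor n/\Lambda\rfloor-1,\qquad J_i=\{(i-1)\Lambda+1,\dots,i\Lambda\}.\]
For $1\le i\le m$, slab $i$ consists of the first $L$ layers of $J_i$. Realize these slabs independently as in Section~\ref{sec:peaks}. In every other layer each site carries a single item, namely its weight.

The boundary data of slab $i$ are as follows. The value $\phi^-(y)$ is that of the best path from the origin to $((i-1)\Lambda,y)$, and $\phi^+(y)$ is that of the best path from $(i\Lambda,y)$ to $(n,x)$. Each includes the weight at $y$, except at the origin. These data are independent of slab $i$. For a geodesic $\gamma$ put
\[V_i(\gamma)=V(\gamma_{i\Lambda},G),\]
where the velocity is that of slab $i$.

\subsection{Near ties}
Let $\mu\ge1$ and suppose that $1\le i\pm\mu\le m$. Let $\cB^\pm(i,\mu,T)$ be the event that there are two paths with the following properties:
\begin{itemize}
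\item both have value at least $G-T$;
\item they meet at some time in $J_i$;
\item they are apart at all times in $J_{i\pm1}\cup\dots\cup J_{i\pm\mu}$.
\end{itemize}

\begin{lemma}\label{lm:near}
For both signs and uniformly in $\mu$,
\[\sum_i\P\bigl(\cB^\pm(i,\mu,5B)\bigr)\le n^{o(1)}m/\mu.\]
\end{lemma}

\begin{proof}
Let $T=5B$. Call $(t,z)$ a \emph{pinch} if every path of value at least $G-T$ visits it. Each layer has at most one pinch. Let $E_i$ be the event that there is a pinch at some time in $J_i$ and at no time in $J_{i\pm1}\cup\dots\cup J_{i\pm\mu}$. Indices $i$ for which $E_i$ occurs are more than $\mu$ apart. Hence $\sum_i\one_{E_i}\le2m/\mu$.

Suppose that two paths as in $\cB^\pm(i,\mu,T)$ meet at $(t,z)$ with $t\in J_i$. Add $3T$ to $\w_{t,z}$. The new last-passage time lies in $[G+2T,G+3T]$. The two paths remain within $T$ of it, and no path that avoids $(t,z)$ does. So $(t,z)$ is now a pinch and $E_i$ occurs.

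By \eqref{raise}, the density of the old configuration is at most
\[\exp\bigl(C\log^{q+1}(2+3T)\bigr)=n^{o(1)}\]
times that of the new one. For fixed $t$, the events that $(t,z)$ is a pinch are disjoint in $z$. Summing over $z$ and $t$ gives $\P(\cB^\pm(i,\mu,T))\le n^{o(1)}\Lambda\,\P(E_i)$.
\end{proof}

\subsection{The tie measure}
Condition on all records and on the positions of all peaks. The values of the items are then independent variables with densities. A choice of one item in each layer $1,\dots,n-1$ determines a path, and its value is an affine function of these variables.

Take an ordered pair of distinct choices. The difference of their values has coefficients $0$ and $\pm1$. On the hyperplane where this difference vanishes, define a measure as follows: solve for one variable whose coefficient is nonzero, insert the solution into the joint density, and integrate over the other variables. The result does not depend on the variable solved for. Indeed, it is the joint density times surface measure, divided by the Euclidean norm of the coefficient vector.

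Restrict this measure to the set where both choices are optimal, sum over all ordered pairs, and average over the conditioning. We obtain a measure $\Q$ on triples consisting of a configuration and two geodesics $\gamma,\gamma'$. It is symmetric in $\gamma$ and $\gamma'$. For functions $U,U'$ of a configuration and a geodesic, put
\[\cE(U,U')=\frac12\int\bigl(U(\gamma)-U(\gamma')\bigr)\bigl(U'(\gamma)-U'(\gamma')\bigr)\,d\Q.\]
This form is positive semidefinite.

\begin{lemma}\label{lm:dom}
Let $t=i\Lambda$. Let $\cB$ and $\cB'$ be events determined by the weights, such that increasing any one weight by at most $1$ maps $\cB$ into $\cB'$. Then
\[\Q(\cB,\ \gamma_t\ne\gamma'_t)\le C\,\P(\cB').\]
Moreover, $\Q$-almost everywhere on $\{\gamma_t\ne\gamma'_t\}$, the best path to $(n,x)$ from any site of any layer $s\ge t$ is unique.
\end{lemma}

\begin{proof}
On $\{\gamma_t=y\ne\gamma'_t\}$ we solve for $\w_{t,y}$. Given all other variables, the best choice through $(t,y)$ and the best choice avoiding it are almost surely unique. They tie at a single value $\w^*$ of $\w_{t,y}$. Thus
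\[\Q(\cB,\ \gamma_t=y\ne\gamma'_t)=\E\bigl[f(\w^*)\,\one_\cB\big|_{\w_{t,y}=\w^*}\bigr],\]
where $f=0$ on $(-\infty,0]$. For $\w_{t,y}\in(\w^*,\w^*+1)$ the geodesic visits $(t,y)$. So by \eqref{raise} the right side is at most $C\,\P(\cB',\ \gamma_t=y)$. Sum over $y$.

The same computation shows that the $\Q$-law of the variables other than $\w_{t,y}$ is absolutely continuous with respect to their $\P$-law. This gives the last claim.
\end{proof}

The difference $V_i(\gamma)-V_i(\gamma')$ vanishes unless $\gamma_{i\Lambda}\ne\gamma'_{i\Lambda}$. So Lemma~\ref{lm:dom}, applied to the sure event, gives
\be\label{diag}
|\cE(V_i,V_{i'})|\le C\Gamma^2\qquad\text{for all }i,i'.
\ee

\section{Curvature}\label{sec:curv}

\subsection{The estimate at finite size}
Let $\Gb^\T_n$ be the mean last-passage time on the torus, and put
\[\cM(x)=\sum_{j,j'=0}^ka_ja_{j'}\,\Gb^\T_n\bigl(x+(j+j')\ev\bigr).\]
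Let $p^\pm(i,\mu)$ be the sum of the probabilities $\P(\cB^\pm(i,\mu,5B))$ over the endpoints $x+j\ev$, $0\le j\le k$. Lemma~\ref{lm:near} gives
\be\label{psum}
\sum_ip^\pm(i,\mu)\le n^{o(1)}m/\mu.
\ee

\begin{proposition}\label{pr:gram}
Let $1\le i<i'\le m$ with $i'-i\ge3$, and let $\mu=\lfloor(i'-i-1)/2\rfloor$. Then
\[|\cM(x)-\cE(V_i,V_{i'})|\le n^{o(1)}\bigl(p^+(i,\mu)+p^-(i',\mu)+n^{-2}\bigr).\]
\end{proposition}

\begin{proof}
Write $\approx$ for equality up to the stated error. Let $s=(i+\mu)\Lambda$, and abbreviate
\[\cB^+=\cB^+(i,\mu,5B-1),\qquad \cB^-=\cB^-(i',\mu,5B-1).\]
The blocks $J_{i+1},\dots,J_{i+\mu}$ end by time $s$, and the blocks $J_{i'-\mu},\dots,J_{i'-1}$ come after time $s$.

\smallskip
{\bf Step 1: the later shift.}
Replace $K$ by $K_j$ on the step into slab $i$. Translating all later layers by $j\ev$ turns this model into the original one, with endpoint $x+j\ev$ and with $\kappa j$ added to every value. If we also use $K_{j'}$ on the step into slab $i'$, the mean last-passage time becomes
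\[\Gb^\T_n\bigl(x+(j+j')\ev\bigr)+\kappa(j+j').\]
The last term disappears when we sum against $a_ja_{j'}$.

Let $\gamma^{(j)}$ be the geodesic of the model with only the shift at slab $i$. Apply Lemma~\ref{lm:move}(a) to slab $i'$, conditionally on everything outside that slab. This gives
\be\label{st1}
\cM(x)\approx\sum_ja_j\,\E\bigl[V_{i'}(\gamma^{(j)})\bigr],
\ee
where each velocity is computed with the boundary data of its own model.

\smallskip
{\bf Step 2: forgetting the past.}
For $z\in\T$ consider the last-passage problem from $(s,z)$ to $(n,x)$. Let $U(z)$ be the value of $V_{i'}$ on its geodesic, computed with the boundary data of that problem. Thus $U$ depends only on the layers after time $s$. We claim that every geodesic $\gamma$ of the full problem satisfies
\be\label{forget}
V_{i'}(\gamma)=U(\gamma_s)\qquad\text{off the event }\cB^-,
\ee
provided that the best path from $(s,\gamma_s)$ to $(n,x)$ is unique.

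Let $\tilde\phi^-\le\phi^-$ be the entry data of slab $i'$ obtained by allowing only paths through $(s,\gamma_s)$. Up to an additive constant, these are the data used in $U(\gamma_s)$. The route of $\gamma$ in slab $i'$ belongs to $\Sigma(G)$, and $\tilde\phi^-=\phi^-$ at its entry. Suppose that \eqref{forget} fails. By Lemma~\ref{lm:local}, its component in $\Sigma(G)$ contains a route at whose entry $\tilde\phi^-<\phi^-$. So there are adjacent routes $\sigma,\sigma'\in\Sigma(G)$ with
\[\tilde\phi^-(\sigma_0)=\phi^-(\sigma_0)\qquad\text{and}\qquad\tilde\phi^-(\sigma'_0)<\phi^-(\sigma'_0).\]
Extend both optimally to full paths, choosing the extension of $\sigma$ to pass through $(s,\gamma_s)$. By \eqref{tame} both paths have value at least $G-2B-1$, and they meet at a time in $J_{i'}$. They cannot meet at a time in $[s,(i'-1)\Lambda]$. Otherwise we could exchange their initial parts and obtain $\tilde\phi^-(\sigma'_0)=\phi^-(\sigma'_0)$. So $\cB^-$ occurs, and \eqref{forget} is proved.

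The same argument applies in each shifted model, with the same function $U$. Hence \eqref{st1} becomes
\be\label{st2}
\cM(x)\approx\sum_ja_j\,\E\bigl[U(\gamma^{(j)}_s)\bigr].
\ee

\smallskip
{\bf Step 3: the earlier shift.}
In this step clusters and densities refer to slab $i$. For an exit $y$, let $\pi(y)$ be the position at time $s$ of the best path from $(i\Lambda,y)$ to $(n,x)$. Then $\gamma^{(j)}_s=\pi(Y_j)$. Let $\cA$ be the event that $\pi$ is constant on every $u_0$-cluster. Both $\cA$ and the function $U\circ\pi$ are determined by the records of slab $i$ and the variables outside slab $i$.

We have
\be\label{Ac}
\cA^c\subset\cB^+.
\ee
Indeed, on $\cA^c$ two routes of $\Sigma(u_0)$ share an item and have different values of $\pi$ at their exits. By \eqref{tame} their values are at least $G-4B-2\ge G-(5B-1)$. Their best continuations are apart until time $s$, because two such continuations coincide once they have met.

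Condition on the records of slab $i$ and the variables outside it, and suppose that $\cA$ holds. For $\tau\in\R$, the set $A=\{y:U(\pi(y))>\tau\}$ splits no $u_0$-cluster. So the routes that can be optimal and exit in $A$ use different items from those that exit in $A^c$. Compute $\Q$ by solving for an item of $\gamma'$ in slab $i$. This shows that the conditional $\Q$-integral of $V_i(\gamma)$ over $\{\gamma_{i\Lambda}\in A,\ \gamma'_{i\Lambda}\notin A\}$ equals $\int_{u_0}^\infty\sff_{A^c}\sv_A\,du$. In the same way, the integral of $V_i(\gamma')$ over this set equals $\int_{u_0}^\infty\sff_A\sv_{A^c}\,du$.

By the symmetry of $\Q$, the integral in Lemma~\ref{lm:move}(b) is therefore the conditional $\Q$-integral of
\[\tfrac12\bigl(V_i(\gamma)-V_i(\gamma')\bigr)\bigl(\one_A(\gamma_{i\Lambda})-\one_A(\gamma'_{i\Lambda})\bigr).\]
Integrate over $\tau\in[-\Gamma,\Gamma]$ and take expectations on $\cA$. By \eqref{Ac}, the contribution of $\cA^c$ to \eqref{st2} is within the allowed error. We obtain
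\be\label{st3}
\cM(x)\approx\frac12\int_\cA\bigl(V_i(\gamma)-V_i(\gamma')\bigr)\bigl(U(\gamma_s)-U(\gamma'_s)\bigr)\,d\Q.
\ee

\smallskip
{\bf Step 4: conclusion.}
The integrands in \eqref{st3} and in $\cE(V_i,V_{i'})$ are bounded by $4\Gamma^2$, and they vanish unless $\gamma_{i\Lambda}\ne\gamma'_{i\Lambda}$. On that set, Lemma~\ref{lm:dom} supplies the uniqueness of paths needed for \eqref{forget} and \eqref{Ac}. So the two integrals differ by at most
\[C\Gamma^2\,\Q\bigl(\cB^+\cup\cB^-,\ \gamma_{i\Lambda}\ne\gamma'_{i\Lambda}\bigr).\]
Increasing one weight by at most $1$ maps each near-tie event with tolerance $5B-1$ into the same event with tolerance $5B$. By Lemma~\ref{lm:dom}, the last display is at most $C\Gamma^2\bigl(p^+(i,\mu)+p^-(i',\mu)\bigr)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:finite}]
Positivity of $\cE$ gives $\sum_{i,i'}\cE(V_i,V_{i'})\ge0$. Use \eqref{diag} for the pairs with $|i-i'|\le2$, and Proposition~\ref{pr:gram} for the other $(m-2)(m-3)$ pairs. Each $\mu$ corresponds to two values of $i'-i$. So \eqref{psum} yields
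\[0\le(m-2)(m-3)\,\cM(x)+n^{o(1)}\Bigl(m+\sum_{\mu=1}^m\frac m\mu\Bigr).\]
Since $m=n^{1-o(1)}$, we conclude that
\be\label{Mlow}
\cM(x)\ge-n^{-1+o(1)}\qquad\text{uniformly in }x\in\T.
\ee

Now let $\Delta$ be the forward difference in direction $\ev$, and put
\[P=\sum_{r=1}^k\frac{(-1)^{r-1}}r\,\Delta^{r-1},\qquad\psi=P^2\,\Gb^\T_n.\]
Then $\cM=\Delta^2\psi$. Summing \eqref{Mlow} against a tent function gives
\[2\psi(x)-\psi(x+r\ev)-\psi(x-r\ev)\le r^2n^{-1+o(1)}.\]
The operator $P^2$ is a linear combination of translations by at most $2k$ steps. Its coefficients sum to $1$, and their absolute values sum to at most $4^k$. Since $\Gb_n^\T$ is $\kappa$-Lipschitz,
\[|\psi-\Gb^\T_n|\le2\kappa k4^k=n^{o(1)}.\]
Lemma~\ref{lm:torus} transfers the bound from $\T$ to $\Z^d$. For bounded $n$ the theorem follows from the Lipschitz property.
\end{proof}

\subsection{Passage to the limit}\label{sec:limit}
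We now work on $\Z^d$ again.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $|v|\le R$; constants may depend on $R$. Take a large integer $J$, and let $\gamma$ be the geodesic from the origin to $(Jn,y)$, where $y=\lfloor Jnv\rfloor$. Put $x_i=\gamma_{in}-\gamma_{(i-1)n}$ for $1\le i\le J$. By \eqref{length},
\be\label{xsum}
\E\sum_i|x_i|\le\E\|\gamma\|\le CJn.
\ee
We first show that, for some $\beta\in(0,1)$ depending only on $p$ and $d$,
\be\label{block}
\Gb_{Jn}(y)\le\E\sum_{i=1}^J\Gb_n(x_i)+CJn^{1-\beta}.
\ee

Let $T=n^{1/4}$. Let $\widehat G_i(z,z')$ be the last-passage time from $((i-1)n,z)$ to $(in,z')$ for the truncated weights $\w\wedge T$. Then
\[G_{Jn}(y)\le\sum_i\widehat G_i(\gamma_{(i-1)n},\gamma_{in})+JT+\sum_t(\w_{t,\gamma_t}-T)^+.\]
By Lemma~\ref{lm:greedy} and \eqref{xsum}, the last sum has mean at most $CJnI(T)$, and $I(T)$ decays like a power of $n$.

Changing one layer changes $\widehat G_i(z,z')$ by at most $T$, and its mean is at most $\Gb_n(z'-z)$. So the bounded differences inequality gives
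\[\E\exp\bigl\{n^{-3/4}\bigl(\widehat G_i(z,z')-\Gb_n(z'-z)\bigr)\bigr\}\le e^{1/8}.\]
Let $X$ be the supremum, over all sequences $0=z_0,z_1,\dots,z_J$, of
\[\sum_i\bigl\{\widehat G_i(z_{i-1},z_i)-\Gb_n(z_i-z_{i-1})-n^{-1/4}|z_i-z_{i-1}|\bigr\}.\]
The blocks are independent, and $\sum_ze^{-|z|/n}\le Cn^d$. Hence $\E\exp(n^{-3/4}X)\le(Cn^d)^J$, and so $\E X\le CJn^{3/4}\log(2n)$. Together with \eqref{xsum} this proves \eqref{block}.

Let $1\le r\le n$. Apply Theorem~\ref{th:finite} to $x_i$ when $|x_i|\le n^3$, and the Lipschitz bound otherwise. Since $\Gb_n\le ng(\cdot/n)$, we get
\[2\Gb_n(x_i)\le ng\Bigl(\frac{x_i+r\ev}n\Bigr)+ng\Bigl(\frac{x_i-r\ev}n\Bigr)+Cn^\e\Bigl(1+\frac{r^2}n\Bigr)+2\kappa r\,\frac{|x_i|}{n^3}.\]
Sum over $i$, and use the concavity of $g$, \eqref{xsum} and \eqref{block}. Then divide by $Jn$ and let $J\to\infty$:
\[2g(v)-g\bigl(v+\tfrac rn\ev\bigr)-g\bigl(v-\tfrac rn\ev\bigr)\le Cn^\e\Bigl(\frac1n+\frac{r^2}{n^2}\Bigr)+Cn^{-\beta}.\]
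Given $\delta\in(0,1]$, choose $n=\lceil\delta^{-2/\beta}\rceil$ and $r=\lceil\delta n\rceil$. The left side is nondecreasing in the step size. After renaming $\e$, we have for every coordinate vector
\be\label{second}
2g(v)-g(v+\delta\ev)-g(v-\delta\ev)\le C\delta^{2-\e}.
\ee

Let $h$ be any supergradient of $g$ at $v$. The function $w\mapsto g(v)+h\cdot w-g(v+w)$ is convex and nonnegative. By \eqref{second} it is at most $C\delta^{2-\e}$ at the points $\pm\delta\ev$. Hence it obeys the same bound on their convex hull $\{|w|\le\delta\}$. This proves differentiability and \eqref{taylor}.

Finally, \eqref{taylor} and concavity give
\[\bigl(\nabla g(v)-\nabla g(v')\bigr)\cdot w\le C\bigl(|w|+|v-v'|\bigr)^{2-\e}\]
for bounded $v$, $v'$ and $w$. Taking the supremum over $|w|=|v-v'|$ gives the H\"older continuity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
By Alexandrov's theorem, for almost every $h$ the gradient $v=\nabla H(h)$ exists and
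\[H(h+h')\le H(h)+v\cdot h'+C\,h'\cdot h'\qquad\text{for small }h'.\]
By duality, $\nabla g(v)=-h$ and $H(h)=g(v)+h\cdot v$. Insert $h'=w/(2C)$ into
\[g(v+w)\le H(h+h')-(h+h')\cdot(v+w).\]
For small $w$ this gives $g(v)+\nabla g(v)\cdot w-g(v+w)\ge w\cdot w/(4C)$. Combined with \eqref{taylor}, it yields the limit.

The map $-\nabla g$ sends the set of these $v$ onto a set of positive Lebesgue measure, and it is locally $(1-\e)$-H\"older. So the set has Hausdorff dimension at least $d(1-\e)$ for every $\e>0$.
\end{proof}

\section{Scaling exponents}\label{sec:kpz}

\begin{proof}[Proof of Theorem~\ref{th:kpz}]
Since the weights have all moments, for each $\e>0$ it holds with overwhelming probability that $\w_{t,z}\le(n+|z|)^\e$ for all $1\le t\le2n$ and all $z$. With \eqref{ass:K} this gives $\chi(v)\le1$. So we may assume $\xi(v)<1$. Choose $\xi$, $\beta$, $\chi$ and $\theta$ with
\[\xi(v)<\xi<\beta<1,\qquad\chi>\chi(v),\qquad\max\{\beta\chi,\,2\xi-\beta\}<\theta<1.\]
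We show that $\chi(v)\le\theta$. Every statement below holds with overwhelming probability, uniformly for $x/n$ in a small fixed neighborhood of $v$. We may therefore take union bounds over polynomially many points.

Let $Z(y,z)$ be the last-passage time from $(0,y)$ to $(n,z)$, minus $ng((z-y)/n)$. We first claim that
\be\label{osc}
\text{$Z(y,z)$ varies by $O(n^\theta)$ over $|y|,\,|z-x|\le4n^\xi$.}
\ee
Take two such pairs $(y,z)$ and $(y',z')$, and let $n'=\lfloor n^\beta\rfloor$. In the geodesic for $(y,z)$, replace the first $n'$ steps and the last $n'$ steps by geodesics that start at $y'$ and end at $z'$, respectively.

Each of the two old and two new pieces has displacement $w=n'x/n+O(n^\xi)$. Hence its value is $n'g(w/n')+O(n^{\beta\chi})$. By Theorem~\ref{th:main}, with $\e$ small,
\[n'g(w/n')=n'g(x/n)+\nabla g(x/n)\cdot(w-n'x/n)+O(n^\theta).\]
The centering terms in $Z$ have the same kind of expansion, and all linear terms cancel. So $Z(y',z')\ge Z(y,z)-O(n^\theta)$. By symmetry this proves \eqref{osc}.

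Let $r=\lceil3n^\xi\rceil$. The geodesics for $Z(0,x)$ and $Z(r\ev,x+r\ev)$ stay in disjoint tubes. So these variables coincide with two i.i.d.\ variables, which by \eqref{osc} differ by $O(n^\theta)$. Each is therefore within $O(n^\theta)$ of a median, which we call $d_n(x)$. By \eqref{osc} again,
\be\label{conc}
Z(y,z)=d_n(x)+O(n^\theta)\qquad\text{for all }|y|,\,|z-x|\le4n^\xi.
\ee

The geodesic from the origin to $(2n,2x)$ is within $2n^\xi$ of $x$ at time $n$. Apply \eqref{conc} to its two halves, and use Theorem~\ref{th:main} once more. This gives the deterministic relation
\[d_{2n}(2x)=2d_n(x)+O(n^\theta).\]
By the subadditive ergodic theorem, $2^{-i}d_{2^in}(2^ix)\to0$ as $i\to\infty$. Since $\theta<1$, iteration gives $d_n(x)=O(n^\theta)$. With \eqref{conc} this shows that $\chi(v)\le\theta$.

Letting $\chi$, $\xi$ and $\theta$ decrease, we obtain $\chi(v)\le\max\{\beta\chi(v),\,2\xi(v)-\beta\}$. So either $\chi(v)=0$ or $\chi(v)\le2\xi(v)-\beta$. Now let $\beta\uparrow1$.
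\end{proof}

\appendix

\section{Smoothness in the shift}\label{app:smooth}

This appendix proves Lemma~\ref{lm:smooth}. All probabilities are conditional on $\cR$. Setting $\phi^+=-\infty$ off $S$, we may drop $S$ from the notation.

We make two changes, each of which alters every $\sF_j(u)$ by at most $\eta$. First, by \eqref{reg}, we maximize over regular routes only. Second, we remove the restrictions on the ranges of the peak values and of $\zeta^1,\dots,\zeta^k$. The value $y_z$ of a peak $z$ then has a positive density $p_z$ on $\R$ with $|(\log p_z)'|\le3/b$. If there is no regular route of finite value, then $\sF_j$ does not depend on $j$ and there is nothing to prove. Otherwise we show that
\be\label{goal}
|\Delta^r\sF(u)|\le(Ck/b)^r.
\ee
This is negligible for $r>k/2$.

\subsection{Spreading the shift over the sections}
For $\theta,\theta'\in[0,1]^k$ consider the following model.
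\begin{itemize}
\item The step into the first layer of section $i$ has cost $(1-\theta_i)K+\theta_iK_1$. All other steps have cost $K$.
\item For each peak in a layer before section $i$, the variable $\zeta^i$ is replaced by $\zeta^i-1$ with probability $\theta'_i$. These replacements are independent, and each moves the peak by $\ev$. We continue to write $\zeta^i$ for the result.
\end{itemize}
Let $\Phi(\theta,\theta')$ be the probability that every regular route has value at most $u$.

Suppose that $\theta\in\{0,1\}^k$ and $j=\sum_i\theta_i$. Start from the model with the $j$th shift. Translate each layer by $\ev$ times the sum of the $\theta_i$ over the sections that begin after it. This turns the shift of the first step into the costs listed above. It moves the peaks as prescribed by $\theta'=\theta$, and it preserves the law of the backgrounds. Hence
\[\sF_j(u)=\Phi(\theta,\theta).\]
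So $\Delta^r\sF(u)$ is the mixed difference of $\Phi(\theta,\theta)$ in $\theta_1,\dots,\theta_r$, with the other coordinates equal to $0$.

Write each simultaneous change of $(\theta_i,\theta'_i)$ as a change of $\theta_i$ plus a change of $\theta_i'$. This expresses $\Delta^r\sF(u)$ as a sum of $2^r$ mixed differences of $\Phi$. Each is taken in $r$ distinct parameters, with the others held fixed. We bound such a difference by differentiating in one parameter at a time. We treat the parameters $\theta_i$ first, in decreasing order of $i$, and then the parameters $\theta'_i$.

\subsection{Procedures}
A \emph{query} specifies a set of deleted peaks. Its \emph{answer} is the best regular route that avoids these peaks, if there is one, together with its value and the variables attached to its items. A \emph{procedure of depth $\rho$} makes $\rho$ successive queries and outputs a number $\Psi$. The queries and the output may depend on earlier answers and on independent auxiliary randomness. Thus $\Phi=\E\Psi$ for a procedure of depth $1$ with $|\Psi|\le1$.

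For a peak $z$, let $\Psi^z$ be the output obtained when $z$ is added to every deleted set. Three facts are immediate.
\begin{itemize}
\item $\Psi^z$ does not depend on the variables attached to $z$.
\item If $z$ occurs in no answer, then $\Psi^z=\Psi$.
\item If $z$ first occurs in answer number $J$, then deleting $z$ does not change the first $J-1$ answers.
\end{itemize}

\begin{lemma}\label{lm:step}
Let $\Psi$ be the output of a procedure of depth $\rho$. Let $(w_z)$ be bounded random variables, indexed by the peaks, with $\E[w_z\Psi^z]=0$. Suppose that the numbers $w_z$ for the peaks in any answer can be read from that answer, and that their absolute values sum to at most $C/b$. Then
\[\sum_z\E[w_z\Psi]=\E\Psi',\]
where $\Psi'$ is the output of a procedure of depth $\rho+1$ and $\sup|\Psi'|\le2C\rho\,b^{-1}\sup|\Psi|$.
\end{lemma}

\begin{proof}
The sum equals $\E\sum_zw_z(\Psi-\Psi^z)$, and only peaks that occur in an answer contribute. The new procedure is as follows. Choose $J$ uniformly in $\{1,\dots,\rho\}$, and run the old procedure up to its $J$th answer. Let $w$ be the sum of $|w_z|$ over the peaks that occur in this answer for the first time. If $w=0$, output $0$. Otherwise choose one of these peaks with probability $|w_z|/w$, and toss a fair coin.

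On heads, finish computing $\Psi$ and output $2\rho w\operatorname{sgn}(w_z)\Psi$. On tails, compute $\Psi^z$ and output $-2\rho w\operatorname{sgn}(w_z)\Psi^z$. In the second case the first $J-1$ answers can be reused, so at most $J+(\rho-J+1)=\rho+1$ queries are made.
\end{proof}

\subsection{The cost parameters}
Suppose that $\theta_i$ is the next parameter to be treated. We maintain the following two properties of the current procedure.
\begin{itemize}
\item[(i)] It deletes only peaks that lie after section $i$.
\item[(ii)] From each answer it uses only the total value, the position in the last layer of section $i$, and the part of the route after section $i$.
\end{itemize}
Both hold for the initial procedure.

A \emph{partial route} starts at an entry and stops in some layer. We require it to use a peak in each section that it completes. By (i) and (ii), $\Psi$ is a function of the layers after section $i$ and of the best values of partial routes ending at the sites of the last layer of section $i$.

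For a peak $z$ in section $i$, let $c_z$ be the best value of a partial route ending at $z$, with $y_z$ itself not counted. Put $X_z=y_z+c_z$. Every regular route uses a peak in section $i$. So $\Psi$ is a function of the variables $X_z$ and of variables other than the peak values in section $i$, and this function does not involve $\theta_i$.

Hold those other variables fixed. We have
\[c_z=\max\Bigl\{c^{\rm first}_z(\theta_i),\ \max_{z'}\bigl(X_{z'}+\mathrm{link}(z',z)\bigr)\Bigr\}.\]
Here $z'$ runs over the peaks of section $i$ in earlier layers, and $\mathrm{link}(z',z)$ is the best value of a connection from $z'$ to $z$ through backgrounds. The term $c_z^{\rm first}$ is the best value among partial routes on which $z$ is the first peak of section $i$. It is piecewise affine in $\theta_i$, with slopes in $[0,2\kappa]$.

The map $(y_z)\mapsto(X_z)$ is triangular with unit Jacobian. So $(X_z)$ has density $\prod_zp_z(X_z-c_z)$, whose logarithm is Lipschitz in $\theta_i$. It follows that $\E\Psi$ is absolutely continuous in $\theta_i$, and that almost everywhere
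\[\frac\partial{\partial\theta_i}\E\Psi=\sum_z\E[w_z\Psi],\qquad w_z=-\dot c_z\,(\log p_z)'(y_z).\]
The sum runs over the peaks of section $i$, and $\dot c_z$ is the derivative of $c_z$ in $\theta_i$ with the variables $X_{z'}$ held fixed. Put $w_z=0$ for all other peaks.

We check the hypotheses of Lemma~\ref{lm:step}. Neither $\dot c_z$ nor $\Psi^z$ depends on $y_z$, and $(\log p_z)'(y_z)$ has mean zero. So $\E[w_z\Psi^z]=0$. Next, let $z$ be a peak of section $i$ that occurs in an answer. By (i), the part of that answer up to $z$ is a best partial route to $z$. Hence, for almost every $\theta_i$ and almost surely, $\dot c_z=0$ unless $z$ is the first peak of the answer in section $i$. In that case $\dot c_z$ is $K-K_1$ evaluated at the step of the answer into section $i$. So the $w_z$ can be read from the answer, and their absolute values sum to at most $6\kappa/b$.

Lemma~\ref{lm:step} now writes the derivative as $\E\Psi'$. The new procedure deletes in addition only a peak of section $i$. From its answers it uses nothing earlier than the position just before section $i$. So (i) and (ii) hold for it with any smaller index in place of $i$. Its rules do not involve the parameters that remain to be treated.

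\subsection{The position parameters}
The parameter $\theta'_i$ enters only through the laws of the variables $\zeta^i_z$, for peaks $z$ before section $i$. Let $w_z$ be the logarithmic derivative in $\theta'_i$ of the mass function of $\zeta^i_z$, evaluated at $\zeta^i_z$. Then
\[\frac\partial{\partial\theta'_i}\E\Psi=\sum_z\E[w_z\Psi].\]
Each $w_z$ has mean zero and is a function of $\zeta^i_z$ alone, so $\E[w_z\Psi^z]=0$. Also $|w_z|\le C/(Lb)$, and an answer contains at most $L$ peaks. So Lemma~\ref{lm:step} applies again.

\smallskip
After $r$ steps, the mixed difference has been written as the integral over $[0,1]^r$ of the mean of an output bounded by $\prod_{\rho=1}^r(C\rho/b)$. Summing the $2^r$ terms proves \eqref{goal}, and with it Lemma~\ref{lm:smooth}. \qed

\section{Tail estimates}\label{app:tail}

The first lemma is a version of the greedy lattice animal bound \cite{Mar}. Put
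\[I(T)=\int_T^\infty(1-F(y))^{1/(d+1)}\,dy\le CT^{1-p/(d+1)}.\]

\begin{lemma}\label{lm:greedy}
On $\Z^d$ or on any torus, for $T>0$, the variable
\[S_n(T)=\sup_{\gamma:\,\gamma_0=0}\Bigl\{\sum_{t=1}^n(\w_{t,\gamma_t}-T)^+-I(T)\|\gamma\|\Bigr\}\]
is nonnegative and satisfies $\E S_n(T)\le CnI(T)$.
\end{lemma}

\begin{proof}
Fix $y>T$, put $\vartheta=(1-F(y))^{1/(d+1)}$, and let
\[Z_y=\sup_\gamma\bigl\{\#\{t\le n:\w_{t,\gamma_t}>y\}-\vartheta\|\gamma\|\bigr\}.\]
Sum over the possible sets of sites with weight above $y$ that a path can visit. This gives
\[\E e^{Z_y}\le\sum_{j=0}^n\binom nj\Bigl(e\,\vartheta^{d+1}\sum_{x\in\Z^d}e^{-\vartheta|x|}\Bigr)^j\le(1+C\vartheta)^n.\]
Hence $\E Z_y\le Cn\vartheta$. Finally, $S_n(T)\le\int_T^\infty Z_y\,dy$.
\end{proof}

Choose $T_0$ with $I(T_0)\le\kappa_0/2$. For $T\ge T_0$, every $n$-step path from the origin has value at most
\be\label{val}
nT+S_n(T)-\tfrac12\kappa_0\|\gamma\|.
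\ee
The path that waits at the origin and makes a single jump to $x$ has value at least $-C(n+|x|)$. It follows that $G_n(x)$ is attained and integrable, and that the geodesic satisfies
\be\label{length}
\E\|\gamma\|\le C(n+|x|).
\ee
It also follows that $g(v)\le C-\kappa_0|v|/2$, so $H$ is finite near the origin.

\begin{lemma}\label{lm:torus}
There is an integer $C_1$ such that, for the torus of side $N=n^{C_1}$ and all large $n$,
\[|\Gb_n(x)-\Gb^\T_n(x)|\le1\qquad\text{whenever }|x|\le2n^3.\]
\end{lemma}

\begin{proof}
Take $C_1\ge4$, and let the two models use the same weights on a fundamental domain centered at the origin. If $c>0$ is small enough, then by \eqref{ass:K} the paths with $\|\gamma\|\le cN$ are the same in both models and have the same values. Let $G'$ be the maximum over these paths. Then $G'\ge-C(n+|x|)$.

Apply \eqref{val} with $T=\kappa_0cN/(4n)$. In either model, every other path has value at most
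\[S_n(T)-\kappa_0cN/4\le G'+S_n(T).\]
So both means lie in $[\E G',\ \E G'+CnI(T)]$. Since $I(T)$ decays like a power of $T$, we have $CnI(T)\le1$ when $C_1$ is large enough.
\end{proof}

\end{document}
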